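\documentclass[a4paper,10pt,english]{smfart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theoreme}{Theorem}[section]
\newtheorem{proposition}[theoreme]{Proposition}
\newtheorem{lemme}[theoreme]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theoreme]{Definition}
\theoremstyle{remark}
\newtheorem{remarque}[theoreme]{Remark}

\def\O{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\AA{{\mathcal A}}
\def\LL{{\mathcal L}}
\def\PP{{\mathbf P}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[Tsen's theorem and Runge approximation]{Tsen's theorem and Runge approximation over the Stein cover of the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be the ring of functions on the Stein curve whose quotient by Frobenius is the Fargues--Fontaine curve. We prove that a nonsingular system of forms of degrees $d_1,\dots,d_r$ over $B$, in more than $d_1+\dots+d_r$ variables, has a non-trivial zero, and that every zero defined near a compact annulus is a limit of global zeros. The bound is optimal and there is no restriction on $p$. The same holds for $p$-adic entire functions, and we also obtain a Runge theorem on the Fargues--Fontaine curve itself.
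\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be an algebraically closed field of characteristic $p$, complete for a non-trivial absolute value, for instance $\mathbf{C}_p^{\flat}$. Let $\varpi\in F$ with $0<|\varpi|<1$. The ring $B^b=W(\O_F)[1/p,1/[\varpi]]$ carries the Gauss norms
\[ \Big|\sum_i [a_i]p^i\Big|_{\rho}=\sup_i |a_i|\rho^i,\qquad 0<\rho<1. \]
Its completion for the norms with $\rho$ in a compact interval $I$ is the ring $B_I$ of functions on an annulus $Y_I$. The union of these annuli is a Stein curve $Y$, with ring of functions $B=\varprojlim B_I$, and the Fargues--Fontaine curve is $X=Y/\varphi^{\mathbf Z}$ (\cite{FF}). Objects on $X$ are usually built on $Y$ first. This is how Le Bras \cite{LB} constructs his cohomology theory for rigid spaces.

The introduction of \cite{LB} lists several similarities between $X$ and the twistor line, the real conic without real points. One of them is Diophantine: Lang \cite{Lang2} conjectured that the function field of the twistor line is (C1), and Fargues \cite{Fargues} made the same conjecture for $X$. Lang's conjecture has recently been proved, by Wu \cite{Wu} and by Beraldo \cite{Beraldo}. Wu deduces it from a Runge theorem: local holomorphic sections of a rationally connected fibration over a real or complex curve can be approximated by global ones. This is the tight approximation property of Benoist and Wittenberg \cite{BW}. The proof builds on work of Gournay \cite{Gournay} and of Du, Guo and Xie (see \cite[\S 1]{Wu}). It starts from a $C^\infty$ section and corrects it by solving a $\bar\partial$-equation, and neither step makes sense $p$-adically.

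In this text we prove a $p$-adic Runge theorem for all smooth Fano complete intersections, and deduce a version of Tsen's theorem on the non-compact curve $Y$. Let $f=(f_1,\dots,f_r)$, $r\geq1$, be forms in $n$ variables, of degrees $d_j\geq 2$, such that
\begin{equation}\label{fano} d_1+\dots+d_r<n. \end{equation}
If the coefficients lie in a domain, we call $f$ \textit{nonsingular} when its Jacobian matrix has rank $r$ at every non-trivial zero over an algebraic closure of the fraction field. A \textit{solution} is a vector $x$ with $f(x)=0$.

\begin{theoreme}\label{main}
Let $f$ be a nonsingular system over $B$ satisfying \eqref{fano}.

$\mathrm{(i)}$ There is a non-zero solution in $B^n$.

$\mathrm{(ii)}$ Let $J,J'$ be compact intervals, with $J$ in the interior of $J'$. Every solution in $B_{J'}^n$ is a limit, in $B_J^n$, of solutions in $B^n$.
\end{theoreme}

The proof applies to classical non-archimedean function theory as well.

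\begin{theoreme}\label{classical}
Let $C$ be an algebraically closed field of characteristic $0$, complete for a non-trivial non-archimedean absolute value, for instance $\mathbf{C}_p$. Let $\Omega$ be the analytic affine line, an open disc or an open annulus over $C$. A nonsingular system over $\O(\Omega)$ satisfying \eqref{fano} has a non-zero solution in $\O(\Omega)^n$. Moreover, a solution defined near a closed concentric disc (or annulus, in the last case) is a uniform limit on it of solutions in $\O(\Omega)^n$.
\end{theoreme}

On the curve itself we get the analogue of Wu's theorem for Fano complete intersections.

\begin{theoreme}\label{curve}
In the situation of Theorem \ref{main} $\mathrm{(ii)}$, assume that each $f_j$ has its coefficients in some eigenspace $B^{\varphi=p^{c_j}}$, and that $J'=[a,b]$ with $b^p<a$, so that $Y_{J'}$ embeds in $X$. For every non-zero solution $x\in B_{J'}^n$ there are line bundles $L_i$ on $X$, solutions $x_i\in H^0(X,L_i)^n$, and trivializations of the $L_i$ over $Y_J$ in which $x_i$ tends to $x$.
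\end{theoreme}

\begin{remarque}
The bound \eqref{fano} cannot be improved. If $\xi=p-[\varpi]$, the form $\sum_{i=0}^{d-1}\xi^iX_i^d$ is nonsingular and has no non-trivial zero, as one sees from the order of vanishing along $\xi$.
\end{remarque}

\begin{remarque}
We do not prove that $\Frac(B)$ is (C1), because nonsingularity is used in an essential way. For a singular form of degree $d$ whose projective singular locus has dimension $s$, Theorem \ref{main} and Bertini's theorem give a zero only when $n>d+s+1$. Rationally connected varieties which are not complete intersections are also out of reach of our method.
\end{remarque}

Let us describe the proof. Solutions on larger and larger annuli have no reason to converge, so the real content is (ii). For this, one has to join two \textit{arbitrary} solutions across a thin annulus. If they were connected by a rational curve, this could be done by patching. We cannot produce such a curve in general. However, a theorem of Koll\'ar \cite{Kollar} provides one when the two solutions are close enough.

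We therefore construct an approximate solution, with a uniformly small error at every point of the Berkovich space, which passes from the first solution to the second. It plays the role of the $C^\infty$ section. A count in the manner of Tsen gives a vector of degree $O(N)$ whose error on the skeleton of the annulus is exponentially small in $N$. The error may be large inside finitely many discs. The key statement, Proposition \ref{filling}, is that such a disc can be filled in as soon as the error on its boundary is \textit{polynomially} small in $N$. Its proof deforms the vector so as to divide the local degree by a fixed factor, at the price of a bounded loss of precision. No model of the variety is used, which is why wild ramification does no harm.

The deformation step is inspired by Mori's bend-and-break \cite{Mori}. Inserting rational curves in order to glue is an idea of Koll\'ar, Miyaoka and Mori \cite{KMM}, also central in \cite{Gournay}. Our gluing argument is a variant of Cartan's lemma, close to the patching of Harbater, Hartmann and Krashen \cite{HHK}. Finally, $Y$ has no field of constants over which to count dimensions. We get around this with Scholze's approximation lemma \cite{Scholze}.
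\\

\textit{Plan of the text.} Section \ref{tree} collects what we need on the geometry of $Y$, and Section \ref{count} contains the dimension count. Approximate solutions are constructed in Section \ref{approx}. Section \ref{gluing} explains how to glue exact local solutions. Theorem \ref{main} is proved in Section \ref{global}, and the two other theorems in Section \ref{others}.
\\

\textit{Conventions and notations.} We write $A=W(\O_F)$, $k$ for the residue field of $F$, and $d=\max d_j$. The norm of a vector is the maximum of the norms of its coordinates. Countably many elements of the rings $B_I$ are always defined over a complete algebraically closed subfield of $F$ with countable value group. To prove the theorems we may thus assume that $|F^\times|$ is countable, and we do so. After slightly enlarging $J$ and shrinking $J'$, all intervals of radii can be taken with endpoints in $|F^\times|$.

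\section{Discs and annuli}\label{tree}

Until the end of Section \ref{global}, we fix a compact interval $I\subset\,]0,1[$ and an interval $I_0$ in its interior. Set $R=B_I$ and $K=\Frac(R)$. By a point $y$ of $Y_I$ we mean a point of the Berkovich spectrum of $R$, normalized by $|[a]|_y=|a|$. Its completed residue field is $\HH(y)$. The residue field of $\HH(y)$ contains $k$, through Teichm\"uller representatives.

An element $\xi=\sum[a_i]p^i\in A$ is called \textit{primitive} if $|a_0|<1$ and $|a_1|=1$. We allow $\xi=p$. We use the following results of \cite[Ch. 2]{FF}. The ring $A/\xi$ is the valuation ring of an algebraically closed complete field $C_\xi$ with tilt $F$, and each element of $C_\xi$ is the image $b^\sharp$ of some $[b]$. The ring $R$ is a principal ideal domain, whose maximal ideals are generated by the primitive elements with $|a_0|\in I$. The corresponding points are called \textit{classical}.

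\begin{lemme}\label{primitive}
If $\xi,\xi'$ are primitive, then $\xi'=u\xi+[b]$ with $u\in A^\times$ and $|b|<1$.
\end{lemme}
\begin{proof}
Choose $b$ such that $\xi'$ has image $b^\sharp$ in $A/\xi$. In $W(k)$, the element $[b]$ maps to $0$, while $\xi$ and $\xi'$ map to uniformizers. Hence $u$ is a unit.
\end{proof}

Put $\delta(\xi,\xi')=|b|$. Then $|\xi'|_y=\max(|\xi|_y,\delta(\xi,\xi'))$ unless these two numbers are equal.

If $u\in R^\times$, both $\log|u|_\rho$ and its opposite are convex in $\log\rho$, so $|u|_\rho=c\rho^m$. The inequality $|\cdot|_y\leq|\cdot|_\rho$ for $\rho=|p|_y$, applied to $u^{\pm1}$, gives $|u|_y=c|p|_y^m$ at every point. Thus each $g\in K^\times$ satisfies, away from its poles,
\begin{equation}\label{factor} |g|_y=c\,|p|_y^m\prod_i|\xi_i|_y^{m_i}, \end{equation}
where $\sum m_i(\xi_i)$ is the divisor of $g$.

Lemma \ref{primitive} and \eqref{factor} give $Y_I$ the same tree structure as a classical annulus, the primitive elements replacing the functions $z-a$ (compare \cite{Ked1}). Let us fix the vocabulary.
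\begin{itemize}
\item The \textit{Gauss point} $\eta(\xi,s)$ is the point at which $|\xi'|=\max(s,\delta(\xi,\xi'))$ for all $\xi'$. If $s\notin|F^\times|$, it is the only point with $|\xi|=s$, and we call it a \textit{cut point}.
\item An \textit{open disc} is a set $D=\{|\xi|<s\}$ with $0<s\leq\delta(\xi,p)$. Its closure $\bar D$ is obtained by adding its \textit{boundary} $\eta(\xi,s)$. Any classical point of $D$ can serve as a centre, and two discs are disjoint or nested.
\item An \textit{annulus} is a set $\{s_1\leq|\xi|\leq s_2\}$, where $\xi=p$ or $s_2<\delta(\xi,p)$. The points $\eta(\xi,s)$ in it form its \textit{skeleton}. The rest is a disjoint union of open discs with boundary on the skeleton, the \textit{side discs}. A cut point has a basis of neighbourhoods consisting of annuli.
\end{itemize}
Along the skeleton of an annulus, $\log|g|$ is a piecewise linear function of $\log s$. Its slope jumps at $s$ by the number of zeros minus the number of poles of $g$ on $\{|\xi|=s\}$. At the boundary of an open disc, the left slope is the number of zeros minus the number of poles in the disc.

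A finite set $P$ of cut points divides $Y_{I_0}$ into finitely many \textit{cells}, the closures of the components of $Y_{I_0}\smallsetminus P$. A cell is defined by inequalities $|\xi|\leq s$ or $|\xi|\geq s$, one for each point $\eta(\xi,s)\in P$ that it contains. Each point of $P$ lies in exactly two cells. By \eqref{factor}, the functions $|\xi|$ generate the topology. By compactness, any open cover of a cell can therefore be refined by cutting this cell at finitely many further cut points.

\begin{lemme}\label{reduction}
Let $c\in F$ with $0<|c|<\delta(\xi,p)\in I$. Put $T=\xi/[c]$ and $\eta=\eta(\xi,|c|)$. Let $R_0\subset K$ be the ring of elements without poles on $\{|T|\leq1\}$. The elements of $R_0$ of norm $\leq 1$ at $\eta$ reduce onto a polynomial ring $k[T]$. If $g\in R_0$ has norm $1$, the degree of its reduction is the number of its zeros on $\{|T|\leq1\}$.
\end{lemme}
\begin{proof}
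We have $|T-[b]|_\eta=1$ for $b\in\O_F$, so the reduction of $T$ is transcendental over $k$. By Lemma \ref{primitive}, a primitive element, divided by a suitable Teichm\"uller representative, reduces to a polynomial of degree $1$ if its zero lies in $\{|T|\leq1\}$, and to a non-zero constant otherwise. The latter case includes $p$.

Every element of $A$ can be written $\sum_{i\geq0}[a_i]\xi^i$. Hence every non-zero element of $B^b$, and by density of $R$, reduces after such a normalization to a non-zero polynomial. Units of $R$ must then reduce to constants. We conclude by factoring $g$.
\end{proof}

In particular, on the skeleton of an annulus, the norm of $\sum[a_i]T^i$ is $\max|a_i||T|^i$.

\begin{definition}
Let $x\in K^n$ be non-zero and without poles in the open disc $D=\{|\xi|<s\}$. Its \textit{degree} $\deg_D(x)\in\mathbf N$ is the left slope at $\log s$ of the convex function $t\mapsto\log|x|_{\eta(\xi,e^t)}$.
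\end{definition}

\begin{lemme}\label{degree}
Let $x$ and $D$ be as in the definition, and let $\eta$ be the boundary of $D$.

$\mathrm{(i)}$ One has $|x|\leq|x|_\eta$ on $D$, with equality if $\deg_D(x)=0$. For $0<c<|x|_\eta$, the set $\{y\in D,\ |x|_y<c\}$ is a finite disjoint union of open discs, at whose boundaries $|x|=c$.

$\mathrm{(ii)}$ If $D_1,\dots,D_m\subset D$ are disjoint open discs, then $\sum\deg_{D_i}(x)\leq\deg_D(x)$.

$\mathrm{(iii)}$ Suppose that $x$ has no pole on an annulus, and that $D$ is a side disc attached at an interior point of the skeleton. Then $\deg_D(x)$ is at most the jump of the slope of $\log|x|$ at this point.
\end{lemme}
\begin{proof}
Assertion (i) follows from \eqref{factor}, applied to the coordinates.

Given finitely many points, a combination $\lambda=\sum[c_i]x_i$, with $(c_i)\in\O_F^n$ of general reduction, satisfies $|\lambda|=|x|$ at these points, and $|\lambda|\leq|x|$ everywhere. If equality holds at the boundary of $D_i$, then $\lambda$ has at least $\deg_{D_i}(x)$ zeros in $D_i$. If equality holds at an interior point of a segment on which $\log|x|$ is linear, it holds on the whole segment, by convexity. For (ii), we can thus arrange in addition that $\lambda$ has exactly $\deg_D(x)$ zeros in $D$. For (iii), we arrange that $\log|\lambda|$ and $\log|x|$ agree on the skeleton near the given point.
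\end{proof}

\section{A principal ideal theorem for Teichm\"uller combinations}\label{count}

The next proposition says that vanishing at a classical point costs one Teichm\"uller parameter, although the residue fields of the classical points are different untilts of $F$.

\begin{proposition}\label{krull}
Let $h_1,\dots,h_r\in K[U_1,\dots,U_q]$ have no constant term. For each $j$, let $S_j$ be a finite set of classical points at which the coefficients of $h_j$ have no pole. Assume $\sum\#S_j<q$. Then for every $\tau>0$ there are $a\in\O_F^q$ with $\max|a_i|=1$, and $g_1,\dots,g_r\in R$ with $|g_j|<\tau$ on $Y_I$, such that
\[ h_j([a_1],\dots,[a_q])-g_j \]
vanishes on $S_j$ for all $j$.
\end{proposition}
\begin{proof}
Let $y\in S_j$ correspond to $\xi$. Evaluating the coefficients of $h_j$ at $y$ gives a polynomial $h_{j,y}$ over $C_\xi$, and the value of $h_j([a])$ at $y$ is $h_{j,y}(a^\sharp)$. Fix $0<\tau'<1$. Apply the approximation lemma \cite[Cor. 6.7 (i)]{Scholze} to the perfectoid algebra $C_\xi\langle U^{1/p^\infty}\rangle$. It gives $h^\flat_{j,y}\in F\langle U^{1/p^\infty}\rangle$ such that
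\[ \max(|h_{j,y}(a^\sharp)|,\tau')=\max(|h^\flat_{j,y}(a)|,\tau')\qquad\text{for all }a\in\O_F^q. \]
In particular $|h^\flat_{j,y}(0)|\leq\tau'$. After a change of norm $\leq\tau'$, each $h^\flat_{j,y}$ is a polynomial without constant term in the variables $U_i^{1/p^m}$, for a common $m$.

There are fewer than $q$ of these polynomials. By Krull's theorem, the quotient of the Tate algebra $F\langle U^{1/p^m}\rangle$ by them has positive dimension. The variables cannot all be topologically nilpotent in this quotient, since it would then be finite over $F$. By the maximum modulus principle, there is a common zero $a$ with $\max|a_i|=1$.

The value of $h_j([a])$ at $y\in S_j$ is then $c_y^\sharp$, with $|c_y|\leq\tau'$. Fix in advance elements $L_y\in R$ equal to $1$ at $y$ and to $0$ at the other points of $S_j$. Then $g_j=\sum_y[c_y]L_y$ is suitable if $\tau'$ is small.
\end{proof}

From now on $f$ is as in Theorem \ref{main}. After multiplying the $f_j$ by a Teichm\"uller representative, their coefficients have norm $\leq1$ on $Y_I$.

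We write annuli in the form $\AA=\{|t|\leq\ell\}$, where $T=\xi/[c]$, $t=\log|T|$, $\ell>0$ and $e^\ell\in|F^\times|$. The points of the skeleton are denoted $\eta(t)$, the norm at $\eta(t)$ is $|\cdot|_t$, and $\|\cdot\|=\max(|\cdot|_{-\ell},|\cdot|_\ell)$.

\begin{lemme}\label{tsen}
Let $x\in K^n$ have no pole on $\AA$. Let $\alpha\in F^\times$, and let $m,k_1,\dots,k_r$ be positive integers with $\sum k_j\leq nm$. There is a vector $v$, with coordinates of the form $\sum_{|i|\leq m}[a_i]T^i$, such that $\|v\|=|\alpha|$ and, for $|t|\leq\ell$,
\[ |v|_t\geq|\alpha|\,e^{-m(\ell+|t|)},\qquad |f_j(x+v)-f_j(x)|_t\leq|\alpha|\max(\|x\|,|\alpha|)^{d_j-1}e^{-k_j(\ell-|t|)}. \]
\end{lemme}
\begin{proof}
Choose $b\in F$ with $|b|=e^{-\ell}$, and take coordinates of the form $[\alpha]\sum_{|i|\leq m}[a_i][b]^{|i|}T^i$. This gives $n(2m+1)>\sum2k_j$ parameters. Apply Proposition \ref{krull} to $h_j=f_j(x+v)-f_j(x)$, with $S_j$ made of $2k_j$ points of the circle $t=0$.

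We get $\|v\|=|\alpha|$. The first inequality follows, since $\log|v|_t$ has its slopes in $[-m,m]$. Let $\Pi_j=T^{-k_j}\prod_{\xi'\in S_j}\xi'/[c]$, so that $|\Pi_j|_t=e^{k_j|t|}$. The quotient $(h_j-g_j)/\Pi_j$ has no pole on $\AA$. Hence $|h_j-g_j|_t\leq\|h_j-g_j\|e^{-k_j(\ell-|t|)}$, which gives the second inequality if $\tau$ is small.
\end{proof}

\section{Approximate solutions}\label{approx}

For non-zero $x,x'\in\HH(y)^n$, define the \textit{defect} and the \textit{distance} by
\[ \df_y(x)=\max_j\frac{|f_j(x)|}{|x|^{d_j}},\qquad \dist_y(x,x')=\max_{i,j}\frac{|x_ix'_j-x_jx'_i|}{|x||x'|}. \]
Both depend only on the points of $\PP^{n-1}(\HH(y))$, and the distance is ultrametric.

Since $f$ is nonsingular, there are a non-zero $\mathfrak d\in R$ and an integer $m$ such that all $\mathfrak dX_i^m$ lie in the ideal of $R[X_1,\dots,X_n]$ generated by the $f_j$ and the $r\times r$ minors of the Jacobian matrix. Call a compact set $S\subset Y_I$ \textit{good} if $\mathfrak d$ has no zero on it. For instance, a non-classical point is good. For $S$ good, there is $\kappa=\kappa(S)\in\,]0,1[$ such that
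\begin{equation}\label{kappa} y\in S,\quad |x|=1,\quad \df_y(x)<\kappa\quad\Longrightarrow\quad\text{some minor has norm}\geq\kappa\text{ at }x. \end{equation}

The local ring $\O_y$ of germs of analytic functions at $y$ is henselian, and its residue field is a henselian valued field, dense in $\HH(y)$ (see \cite[\S 2.4]{KL}). Consequently, for a smooth $\O_y$-scheme $V$, the image of $V(\O_y)$ is dense in $V(\HH(y))$. Together with \eqref{kappa} and Hensel's lemma in $\HH(y)$, this gives:

\begin{lemme}\label{hensel}
Let $S$ be good, $y\in S$ and $0<\epsilon\leq1$. If $\df_y(x)<\kappa^2\epsilon$, there is a solution on a neighbourhood of $y$ whose value at $y$ is non-zero and at distance $<\epsilon$ from $x$.
\end{lemme}

\begin{definition}
An \textit{$\epsilon$-section} over a subset $S'\subset Y_I$ is a family $(z_y)_{y\in S'}$, where $z_y$ is a point of $\PP^{n-1}(\HH(y))$ taken up to distance $<\epsilon$. We require that, locally on $S'$, it be given by a vector of $K^n$ without poles or zeros and with defect $<\epsilon$.
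\end{definition}

Two vectors at distance $<\epsilon$ at a point are so on a neighbourhood. Hence $\epsilon$-sections over finitely many closed subsets glue, provided that they agree on the intersections.

\begin{proposition}\label{filling}
Let $S$ be good and $0<\epsilon\leq\kappa$. There is a function $\sigma:\mathbf N\to\mathbf R$, with $\sigma(N)=O(\log N)$, having the following property. Let $D$ be an open disc with $\bar D\subset S$ and boundary $\eta$. Let $x\in K^n$ be non-zero, without poles in $D$, and such that
\[ \deg_D(x)\leq N,\qquad \df_\eta(x)\leq e^{-\sigma(N)}. \]
Then there is an $\epsilon$-section over $\bar D$ whose value at $\eta$ is $x$.
\end{proposition}
\begin{proof}
Set $\gamma=1/(4n)$ and $\theta=1-\gamma/2$. Choose $\alpha,\beta\in F^\times$ with $|\alpha|<|\beta|<\kappa\epsilon/3$, and put
\[ c_0=\log\frac1\kappa,\qquad c_1=\frac4\gamma\log\frac1{|\alpha|},\qquad c_2=4c_0+\frac{2c_1}\gamma. \]
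Note that $c_1>1$. Define $\sigma(0)=1+\log(1/\epsilon)$ and
\[ \sigma(N)=2d\,\sigma(N-1)\quad(1\leq N\leq4n),\qquad \sigma(N)=\sigma(\lfloor\theta N\rfloor)+dc_2\quad(N>4n). \]
Then $\sigma(N)=O(\log N)$, and $e^{-\sigma(N)}<\epsilon$ for all $N$.

We argue by induction on $N$. Let $\lambda=|x|_\eta$. On $\bar D$ we have $|f_j(x)|\leq e^{-\sigma(N)}\lambda^{d_j}$. So, for $c\geq0$ and $y\in\bar D$,
\begin{equation}\label{loss} |x|_y\geq e^{-c}\lambda\quad\Longrightarrow\quad\df_y(x)\leq e^{-\sigma(N)+dc}. \end{equation}
If $N=0$, the vector $x$ is therefore itself an $\epsilon$-section.
\\

\textit{Step 1: the case $1\leq N\leq4n$.} Let $\sigma'=\sigma(N-1)$. If $|x|\geq e^{-\sigma'}\lambda$ on $D$, we are done by \eqref{loss}. Otherwise this inequality fails at a classical point $\xi$ of $D$, by Lemma \ref{degree} (i). Write $x=\xi x'+([b_1],\dots,[b_n])$, with $|b_i|<e^{-\sigma'}\lambda$ and $x'$ without poles in $D$. At $\eta$, the vector $x'$ has defect $\leq e^{-\sigma'}$ and is at distance $<e^{-\sigma'}$ from $x$. Since $|\xi x'|=|x|$ near $\eta$, we have $\deg_D(x')\leq N-1$. The induction hypothesis applies to $x'$.
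\\

\textit{Step 2: choice of a centre and of a radius.} Assume now $N>4n$. Call \textit{holes} of $x$ the discs making up the set $\{y\in D,\ |x|_y<e^{-c_2}\lambda\}$. Outside the holes, and in particular at their boundaries, the defect is at most $e^{-\sigma(\lfloor\theta N\rfloor)}$. A hole in which $x$ has degree $\leq\theta N$ can thus be filled in by induction. So we may assume that there is a hole $H$ with $\deg_H(x)>\theta N$. By Lemma \ref{degree} (ii), the other holes have degree $<(1-\theta)N\leq\theta N$.

Choose a centre $\xi$ in $H$, so that $D=\{|\xi|<s\}$. On the segment from the boundary of $H$ to $\eta$, the function $\log|x|$ has its slopes in $]\theta N,N]$. This segment contains the points $\eta(\xi,s')$ with $se^{-4c_0/N}\leq s'\leq s$, at which $|x|\geq e^{-4c_0}\lambda$.

The minors of the Jacobian matrix are forms of degree $m_0=\sum(d_j-1)$, and $m_0\leq n-r-1$ by \eqref{fano}. Let $\mu$ be the logarithm of the largest norm of a minor at $x$. It is a convex function of $\log s'$, and \eqref{kappa} gives
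\[ m_0\log|x|-c_0\leq\mu\leq m_0\log|x|. \]
Its average slope on the above range of $s'$ is thus at most $(m_0+\frac14)N$. Choose $s'=|c|\in|F^\times|$ in the interior of this range, such that $\mu$ is linear near $s'$ with slope $\leq(m_0+\frac14)N$. Let $\Delta$ be a minor of largest norm at this radius. After permuting the coordinates, $\Delta=\det\mathbf J$, where $\mathbf J$ is the Jacobian matrix of $f$ at $x$ with respect to the last $r$ variables.

Put $T=\xi/[c]$ and $t=\log|T|$, and let $R_0$ be as in Lemma \ref{reduction}. By convexity, $\log|\Delta|=\mu$ near $t=0$. The number $N_\Delta$ of zeros of $\Delta$ on $\{t\leq0\}$ therefore satisfies
\[ N_\Delta\leq(n-r-\tfrac34)N. \]
Multiply $x$ by a Teichm\"uller representative so that $|x|_0=1$. Then $1\leq\lambda\leq e^{4c_0}$ and $|\Delta|_0\geq\kappa$. Moreover $H=\{t<-L\}$, with
\begin{equation}\label{L} NL\geq c_2-4c_0=2c_1/\gamma,\qquad e^{Nt}\leq|x|_t\leq e^{\theta Nt}\quad(-L\leq t\leq0). \end{equation}
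Finally, fix $t'\in\,]-1/N,0[$ such that $\eta(t')$ is a cut point, and let $D'=\{t<t'\}$. This disc contains $H$.
\\

\textit{Step 3: the deformation.} For a submodule $\LL\subset R_0^r$, let $\bar\LL\subset k[T]^r$ be the $k$-subspace of reductions of its elements of norm $\leq1$ at $\eta(0)$.

Suppose that $\LL'\subset\LL$ has simple quotient, so that $\LL/\LL'\simeq C_{\xi'}$ for some $\xi'$. Then $\bar\LL'$ has codimension $\leq1$ in $\bar\LL$. Indeed, let $l_1,l_2\in\LL$ have norm $1$ and independent reductions. After exchanging them if necessary, $l_1-[b]l_2\in\LL'$ for some $b\in\O_F$, because $\sharp$ is surjective. So $\bar\LL'$ meets every plane of $\bar\LL$ non-trivially.

Let $i_0=\lceil\gamma N\rceil$. The module $\LL=\mathbf J\,T^{i_0}R_0^r$ has colength $N_\Delta+ri_0$ in $R_0^r$, so $\bar\LL$ has at most this codimension in $k[T]^r$. For $M$ large, we can thus find $rM-N_\Delta-ri_0$ vectors $w_i\in T^{i_0}R_0^r$ such that the $\mathbf Jw_i$ have norm $1$ at $\eta(0)$, with linearly independent reductions of degree $<M$. By Cramer's rule, $|w_i|_0\leq1/\kappa$. We take $M$ so large that $e^{Mt'}\leq e^{-\sigma(N)}$.

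Consider $x'=x+(v,w)$, where each of the $n-r$ coordinates of $v$ has the form
\[ [\alpha]\sum_{\gamma N\leq i\leq(1-\gamma)N}[a_i]T^i,\qquad\text{and}\qquad w=[\beta]\sum_i[b_i]w_i. \]
The number of parameters exceeds $rM$ by at least
\[ (n-r)\big((1-2\gamma)N-1\big)-(n-r-\tfrac34)N-r(\gamma N+1)\geq\frac N4-n>0. \]
Apply Proposition \ref{krull} to $h_j=f_j(x')-f_j(x)$, with each $S_j$ made of $M$ points of $D'$, and with $\tau<\min(|\beta|,e^{-\sigma(N)})$.

At $\eta(0)$, the vector $h=(h_j)$ differs from $\mathbf Jw$ by terms of norm at most $\max(|\alpha|,|\beta|^2/\kappa^2)<|\beta|$. Suppose that some $b_i$ has norm $1$. Then some $(h_j-g_j)/[\beta]$ reduces to a non-zero polynomial of degree $<M$. As it has $M$ zeros, this contradicts Lemma \ref{reduction}. Hence it is one of the parameters of $v$ which has norm $1$. We deduce that, for $t\leq0$,
\begin{equation}\label{bounds} |v|_t\geq|\alpha|\,e^{(1-\gamma)Nt},\qquad |x'-x|_t<\frac\epsilon3\,e^{\gamma Nt}. \end{equation}

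Since $|x|_t\geq e^{-1}$ for $-1/N\leq t\leq0$, we have $|x'|_t=|x|_t$ for these $t$, and $x'$ is at distance $<\epsilon$ from $x$ at $\eta(t')$. In particular $\deg_{D'}(x')\leq N$.

The function $h_j-g_j$ has norm $\leq1$ at $\eta(0)$ and has $M$ zeros in $D'$. Its norm on $\bar D'$ is therefore at most $e^{Mt'}$. Thus $|f_j(x')|\leq e^{-\sigma(N)}\lambda^{d_j}$ on $\bar D'$, and \eqref{loss} holds there for $x'$ too.
\\

\textit{Step 4: the new holes have smaller degree.} Call holes of $x'$ the discs making up $\{y\in D',\ |x'|_y<e^{-c_1}\}$. We claim that $x'$ has degree $\leq\theta N$ in each of them. Let $u(t)=\log|x'|_t$. This is a convex non-decreasing function with $u(0)=0$.

Take first $t_1=-c_1/N$, which lies in $[-L,0]$. By \eqref{L}, \eqref{bounds} and the definition of $c_1$,
\[ |v|_{t_1}\geq e^{-(1-3\gamma/4)c_1}>e^{-\theta c_1}\geq|x|_{t_1}. \]
Hence $u(t_1)\geq-(1-3\gamma/4)c_1>-c_1$. The hole containing the centre $\xi$ has its boundary to the left of $t_1$. By convexity, the slope of $u$ there is at most $(1-3\gamma/4)N<\theta N$.

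Any other hole $H'$ lies on a circle $\{|T|=e^t\}$ with $u(t)\geq-c_1$. By \eqref{L} and \eqref{bounds}, $u(-L)\leq-\gamma NL\leq-2c_1$. So $t>-L$, and the left slope of $u$ at $t$ is at least
\[ \frac{\gamma NL-c_1}L\geq\frac{\gamma N}2. \]
This slope is the degree of $x'$ in the disc $\{|T|<e^t\}$, which is disjoint from $H'$. Lemma \ref{degree} (ii) gives $\deg_{H'}(x')\leq N-\gamma N/2=\theta N$. This proves the claim.

Since $e^{-c_1}\geq e^{-c_2}\lambda$, the defect of $x'$ outside its holes is at most $e^{-\sigma(\lfloor\theta N\rfloor)}$. Filling in these holes by induction, we get an $\epsilon$-section over $\bar D'$. On $\bar D\smallsetminus D'$ we use $x$. The holes of $x$ which meet this set are contained in it, because $|x|_{t'}>e^{-c_2}\lambda$. They are different from $H$, so they can be filled in too. The two $\epsilon$-sections agree at $\eta(t')$, and therefore glue.
\end{proof}

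We can now join any two solutions across an annulus.

\begin{proposition}\label{joining}
Let $\AA=\{|t|\leq\ell\}$ be a good annulus and $0<\epsilon\leq\kappa(\AA)$. Let $x_-,x_+\in\O(\AA)^n$ be solutions which vanish nowhere. There are cut points $\eta(t_-),\eta(t_+)$, with $-\ell<t_-<t_+<\ell$, and an $\epsilon$-section over $\{t_-\leq t\leq t_+\}$ whose value at $\eta(t_\pm)$ is $x_\pm$.
\end{proposition}
\begin{proof}
Fix cut points with $\ell(1-\frac1{4n})<\pm t_\pm<\ell$. Let $N$ be a large multiple of $n$. In what follows, $O(1)$ denotes quantities bounded independently of $N$ and $t$.

The ring $R[1/\xi]$ is dense in $\O(\AA)$. Choose vectors $\tilde x_\pm$ with entries in it and $\|\tilde x_\pm-x_\pm\|\leq e^{-d\ell N}$. For $N$ large, $|\tilde x_\pm|_t=|x_\pm|_t$. Put
\[ x=T^{-N}\tilde x_-+T^N\tilde x_+. \]
Then $\log|x|_t=N|t|+O(1)$, and the slopes of this function are $\pm N+O(1)$. When $f_j(x)$ is expanded in powers of $T^N$, the two extreme terms are $T^{\pm d_jN}f_j(\tilde x_\pm)$, which are bounded. Therefore
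\[ \log|f_j(x)|_t\leq(d_j-2)N|t|+O(1). \]

Let $\mu=\ell N/(2n)$. Apply Lemma \ref{tsen} with $m=N-N/n$, $k_j=d_jN$ and $|\alpha|=e^{\ell N-\mu}$, which is allowed by \eqref{fano}. We obtain $v$ with
\[ \log|v|_t\geq\mu-m|t|,\qquad \log|f_j(x+v)-f_j(x)|_t\leq d_jN|t|-\mu+O(1). \]
The functions $\log|x|_t$ and $\log|v|_t$ have no slope in common, so they agree at only finitely many points. By continuity, $x'=x+v$ satisfies $|x'|_t=\max(|x|_t,|v|_t)$ for all $t$. Hence
\[ \log|x'|_t\geq\max(N|t|,\mu/2)-O(1). \]
These estimates show that $x'$ has defect $\leq e^{-\mu+O(1)}$ on the whole skeleton. At $\eta(t_\pm)$ we have $|v|/|x|\leq e^{-\mu/2+O(1)}$, so the distance from $x'$ to $x_\pm$ tends to $0$.

By Lemma \ref{degree} (iii), $x'$ has degree $\leq3N$ in each side disc of $\{t_-\leq t\leq t_+\}$. The degree is $0$ in all but finitely many of them, and in those of degree $0$ the defect is at most its value at the boundary. Now $\mu$ grows linearly in $N$, whereas $\sigma(3N)=O(\log N)$. For $N$ large, Proposition \ref{filling} therefore fills in the remaining discs.
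\end{proof}

The same tools give local solutions.

\begin{proposition}\label{local}
Every $y\in Y_{I_0}$ has a neighbourhood carrying a solution which vanishes nowhere.
\end{proposition}
\begin{proof}
Suppose first that $y$ is classical, defined by $\xi$. The completion of $R$ at $y$ is isomorphic to $C_\xi[[\xi]]$. By Lang's theorem \cite{Lang1}, applied to systems, $f$ has a zero over this ring which is non-zero modulo $\xi$. Some minor $\Delta$ is non-zero at this zero, since $f$ is nonsingular. Approximating, we find $x\in R^n$, non-zero at $y$, with $f_j(x)\in\xi\Delta(x)^2\O_y$ for all $j$. Newton's lemma in the henselian ring $\O_y$ gives the solution.

For the other points, apply Lemma \ref{tsen} to an annulus $\AA$, which need not be good, with $x=0$, $\alpha=1$, $m=rm'$ and $k_j=(d_jr+1)m'$. This is allowed by \eqref{fano}. The resulting vector $v$ satisfies
\[ \df_{\eta(t)}(v)\leq e^{-m'\ell/2}\qquad\text{for }|t|\leq\ell/(4dr+2). \]
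Every Gauss point of $Y_{I_0}$ is such an $\eta(t)$ for a suitable $\AA$. In this case we conclude by Lemma \ref{hensel}, taking $m'$ large.

If $y$ is neither classical nor a Gauss point, the infimum of $|\xi|_y$ over all primitive $\xi$ is not attained, by Lemma \ref{primitive}. Hence $y$ lies in a disc $D=\{|\xi|<s\}$ with $s\in|F^\times|$, $s<\delta(\xi,p)$ and $\bar D$ good. Let $|b|=s$. Then $D$ is a side disc, attached at $\eta(0)$, of an annulus $\AA$ with centre $\xi+[b]$. We have $\deg_D(v)\leq2m$. For $m'$ large, Proposition \ref{filling} gives a $\kappa^2$-section over $\bar D$, and Lemma \ref{hensel} applies at $y$.
\end{proof}

\section{Gluing along rational curves}\label{gluing}

Let $Z\subset\PP^{n-1}_K$ be the smooth complete intersection defined by $f$, and let $\hat Z$ be its affine cone with the vertex removed. For $\nu\geq1$, let $H_\nu$ be the $K$-scheme of polynomial vectors
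\[ \Phi(U)=\Phi_0+\Phi_1U+\dots+\Phi_\nu U^\nu \]
which define a morphism $\phi:\PP^1\to Z$ of degree $\nu$ with $H^1(\PP^1,\phi^*T_Z(-2))=0$.

The morphism $(\Phi_0,\Phi_\nu):H_\nu\to\hat Z\times\hat Z$ is smooth. Indeed, its composite with the projection to $Z\times Z$ is smooth, by deformation theory. Moreover the substitution $\Phi(U)\mapsto a\Phi(bU)$ multiplies $(\Phi_0,\Phi_\nu)$ by $(a,ab^\nu)$, which accounts for the two remaining tangent directions, as $K$ has characteristic $0$.

\begin{definition}
Let $y$ be a non-classical point. Two points of $Z(\HH(y))$ are \textit{linked} if, for some $\nu$, they are the images of $\Phi_0$ and $\Phi_\nu$ for some $\Phi\in H_\nu(\HH(y))$.
\end{definition}

This relation is symmetric. We need to know that nearby points are linked, uniformly in $y$.

\begin{lemme}\label{linked}
For $S$ good, there is $\epsilon_0\in\,]0,1]$ such that, for every non-classical $y\in S$, any two points of $Z(\HH(y))$ at distance $<\epsilon_0$ are linked.
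\end{lemme}
\begin{proof}
We use the following theorem of Koll\'ar (\cite[Th. 1.4]{Kollar}; see \cite{Witt} for the setting of large fields). Over a large field of characteristic $0$, for instance a field with a non-trivial henselian valuation, every rational point of a smooth projective rationally connected variety $V$ is the image of $0$ under a morphism $\phi:\PP^1\to V$, defined over that field, with $\phi^*T_V$ ample.

Suppose that the lemma fails. There are then points $y_i$ and unlinked pairs $z_i,z'_i$ whose distance tends to $0$. Let $\Lambda$ be a non-principal ultraproduct of the fields $\HH(y_i)$, and let $\Lambda^\circ$ be the subring of classes of bounded sequences. This ring contains the ultraproduct of the valuation rings, so it is a henselian valuation ring. Its residue field $\Lambda_0$ carries a non-trivial henselian valuation. It has characteristic $0$, because $|p|$ is bounded below on $Y_I$.

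The ring $R$ maps to $\Lambda^\circ$, and $\mathfrak d$ becomes a unit. So $f$ defines a smooth complete intersection $\mathcal Z$ over $\Lambda^\circ$. Its special fibre is Fano by \eqref{fano}, hence rationally connected (\cite{Campana}, \cite{KMM}). The points $z=(z_i)$ and $z'=(z'_i)$ have the same reduction $z_0$.

Take the curve through $z_0$ given by Koll\'ar's theorem, and compose it with a double cover of $\PP^1$ sending $0$ and $\infty$ to $0$. We get $\phi_0$ over $\Lambda_0$ with $\phi_0(0)=\phi_0(\infty)=z_0$ and $H^1(\phi_0^*T(-2))=0$. Evaluation at $0$ and $\infty$, from the scheme of morphisms $\PP^1\to\mathcal Z$ to $\mathcal Z\times\mathcal Z$, is smooth at $\phi_0$. By Hensel's lemma, $\phi_0$ lifts to a morphism over $\Lambda^\circ$ sending $(0,\infty)$ to $(z,z')$. Its generic fibre gives a point of $H_\nu(\Lambda)$ for some $\nu$. By \L o\'s's theorem, $z_i$ and $z'_i$ are linked for some $i$, a contradiction.
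\end{proof}

\begin{definition}
A \textit{patchwork} on $Y_{I_0}$ consists of a finite set $P$ of cut points and, for each cell $Q$, a solution $x_Q$ on a neighbourhood of $Q$. We require that, at each $y\in P$, the solutions of the two adjacent cells have non-zero values which are linked.
\end{definition}

\begin{proposition}\label{patching}
Given a patchwork, suppose that an annulus $Y_J$ is contained in a cell $Q_0$. Then $x_{Q_0}$ is a limit in $B_J^n$ of solutions in $B_{I_0}^n$.
\end{proposition}
\begin{proof}
The ring $B_{I_0}$ is strongly noetherian (\cite{Ked2}). So Tate's acyclicity theorem holds on its rational subsets, and vector bundles on them correspond to finite projective modules (\cite[\S\S 2.4, 2.7]{KL}).

Around each $y=\eta(\xi,s)\in P$, choose a thin annulus $\AA_y=\{s_-\leq|\xi|\leq s_+\}$ with $s_\pm\in|F^\times|$. We take these annuli pairwise disjoint and disjoint from $Y_J$, and we will shrink them finitely many times. Let $\AA_y^\pm=\{|\xi|=s_\pm\}$ be the two boundary circles. For a cell $Q$, let $W_Q\subset Q$ be the rational subset obtained by replacing each inequality $|\xi|\leq s$ by $|\xi|\leq s_-$, and each inequality $|\xi|\geq s$ by $|\xi|\geq s_+$. The union $W_Q^+$ of $W_Q$ and the adjacent annuli is again rational, and we may assume that $x_Q$ is defined on it.
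\\

\textit{Step 1: deforming the pieces.} Make a general change of coordinates in $\mathrm{GL}_n(\mathbf Q)$. Then the minor $\Delta_Q=\det\mathbf J_Q$ of the Jacobian matrix at $x_Q$, taken for the last $r$ variables, is non-zero at all points of $P\cap Q$. We may assume that it is invertible on the adjacent annuli. For vectors $w$ and $\psi$ of sizes $n-r$ and $r$, Taylor's formula gives
\[ f\big(x_Q+(\Delta_Q^2w,\Delta_Q\psi)\big)=\Delta_Q\mathbf J_Q\big(\psi+G(w,\psi)\big). \]
Here $G$ is a polynomial over $\O(W_Q^+)$ with no constant term and no term linear in $\psi$ alone. Solving $\psi+G(w,\psi)=0$, we get a family of solutions
\[ \Sigma_Q(w)=x_Q+(\Delta_Q^2w,\Delta_Q\psi(w)),\qquad\Sigma_Q(0)=x_Q. \]
It is given by a power series over $\O(W_Q^+)$ which converges for small $w$. Let $\mathrm{pr}$ be the projection on the first $n-r$ coordinates. On an adjacent annulus or boundary circle, a solution close to $x_Q$ is determined by its image under $\mathrm{pr}$.
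\\

\textit{Step 2: deforming the rational curves.} Let $y\in P$. Let $Q$ be the cell on the side $|\xi|\leq s$, and $Q'$ the other one. The scheme of those $\Phi\in H_\nu$ with $\Phi_0=x_Q$ and $\Phi_\nu$ proportional to $x_{Q'}$ is smooth over $\O_y$. For some $\nu$ it has an $\HH(y)$-point, and hence an $\O_y$-point. After shrinking $\AA_y$, this point is defined over $\O(\AA_y)$, with $\Phi_\nu=\lambda_yx_{Q'}$ for a unit $\lambda_y$.

Now use the smoothness of $H_\nu\to\hat Z\times\hat Z$. After shrinking again, the implicit function theorem gives a polynomial $\Phi_y(U;w^-,w^+)$ of degree $\nu$ in $U$, whose coefficients are power series over $\O(\AA_y)$ converging for small $w^\pm$, and such that
\[ f(\Phi_y)=0,\qquad\Phi_{y,0}=\Sigma_Q(w^-),\qquad\Phi_{y,\nu}=\lambda_y\Sigma_{Q'}(w^+). \]
From now on the annuli are fixed. Choose $c\in F$ with $s_-<|c|<s_+$, and put $\tau_y=(\xi/[c])^M$. When $M\to\infty$, the function $\tau_y$ tends to $0$ on $\AA_y^-$, and $\tau_y^{-1}$ tends to $0$ on $\AA_y^+$.
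\\

\textit{Step 3: matching.} We look for small $w_Q\in\O(W_Q)^{n-r}$ and $w_y^\pm\in\O(\AA_y)^{n-r}$ such that, for all $y\in P$,
\[ \Phi_y(\tau_y;w_y^-,w_y^+)=\Sigma_Q(w_Q)\ \text{ on }\AA_y^-,\qquad \Phi_y(\tau_y;w_y^-,w_y^+)=\lambda_y\tau_y^\nu\,\Sigma_{Q'}(w_{Q'})\ \text{ on }\AA_y^+. \]
By Step 1, for $M$ large it suffices that these equalities hold after applying $\mathrm{pr}$. They then read
\[ w_Q-w_y^-=\Delta_Q^{-2}\,\mathrm{pr}\big(\Phi_y(\tau_y)-\Phi_{y,0}\big),\qquad w_{Q'}-w_y^+=\lambda_y^{-1}\Delta_{Q'}^{-2}\,\mathrm{pr}\big(\tau_y^{-\nu}\Phi_y(\tau_y)-\Phi_{y,\nu}\big). \]
This system has the form $\mathsf L(w)=\mathsf E_M(w)$, where $\mathsf L$ is a continuous linear map between Banach spaces which does not depend on $M$.

The map $\mathsf L$ is surjective. Indeed, it is the direct sum over the cells $Q$ of the \v Cech differentials for the cover of $W_Q^+$ by $W_Q$ and the adjacent annuli. On a fixed small ball, both the supremum and the Lipschitz constant of $\mathsf E_M$ tend to $0$. By the open mapping theorem and successive approximations, there is a solution $w$ for $M$ large, and it tends to $0$.

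The solutions $\Sigma_Q(w_Q)$ on the $W_Q$ and $\Phi_y(\tau_y;w_y^-,w_y^+)$ on the $\AA_y$ now agree up to units on the overlaps, and there are no triple overlaps. They define a solution with values in a line bundle on $Y_{I_0}$. This line bundle is trivial, since $B_{I_0}$ is principal. We get a solution $x\in B_{I_0}^n$ whose restriction to $Y_J$ is $u\,\Sigma_{Q_0}(w_{Q_0})$, with $u\in B_J^\times$. It remains to multiply $x$ by an element of $B_{I_0}$ close to $u^{-1}$ in $B_J$.
\end{proof}

\section{Construction of global solutions}\label{global}

\begin{proposition}\label{existence}
Let $J'_1,\dots,J'_q$ be disjoint intervals in the interior of $I_0$. For each $i$, let $J_i$ be an interval in the interior of $J'_i$, and let $x_i\in B_{J'_i}^n$ be a non-zero solution. There is a patchwork in which, for each $i$, some cell is an annulus lying between $Y_{J_i}$ and $Y_{J'_i}$ and carries the solution $x_i$.
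\end{proposition}
\begin{proof}
Cut the skeleton of $Y_{I_0}$ on both sides of each $J_i$, inside $J'_i$. By Proposition \ref{local}, we can cut the other cells further so that each carries, on a neighbourhood, a solution which vanishes nowhere. The vector $x_i$ is non-zero at every non-classical point. So at each cut point $y$ we have two solutions $x_-$ and $x_+$ with non-zero values, but they need not be linked.

Choose a good annulus $\AA$ around $y$ on which both solutions are defined and vanish nowhere. Take these annuli disjoint from one another and from the $Y_{J_i}$, and let $x_-$ belong to the cell on the inner side. Let $\kappa=\kappa(\AA)$, and let $\epsilon_0$ be given by Lemma \ref{linked} for $\AA$.

Proposition \ref{joining} gives a $\kappa^2\epsilon_0$-section over a subannulus $\{t_-\leq t\leq t_+\}$, with values $x_-$ and $x_+$ at the two ends. By Lemma \ref{hensel}, this subannulus is covered by open sets carrying exact solutions which vanish nowhere and stay at distance $<\epsilon_0$ from the section. Replace the cut point $y$ by $\eta(t_-)$ and $\eta(t_+)$, and cut the subannulus into cells which refine this cover. At each new cut point, the two adjacent solutions are at distance $<\epsilon_0$. They are therefore linked.
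\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In (ii), we may assume that the given solution $x_0\in B_{J'}^n$ is non-zero. Choose intervals $J_0=J$, $J_1=J'$, $J_2,\dots$ exhausting $]0,1[$, each in the interior of the next.

The interval $I_0$ above was arbitrary. By Propositions \ref{existence} and \ref{patching}, a non-zero solution $x_i\in B_{J_{i+1}}^n$ can thus be approximated in $B_{J_i}^n$, as closely as we like, by a non-zero solution $x_{i+1}\in B_{J_{i+2}}^n$. Given $\epsilon>0$, choose these inductively with $|x_{i+1}-x_i|\leq2^{-i}\epsilon$ on $Y_{J_i}$. The sequence converges on every annulus. Its limit is a solution in $B^n$, within $\epsilon$ of $x_0$ on $Y_J$. This proves (ii).

For (i), apply Proposition \ref{local} at a cut point $\eta(p,s)$. It gives a non-zero solution on some annulus $Y_{J'}$. A good enough approximation of it is a non-zero solution in $B^n$.
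\end{proof}

\section{Other curves}\label{others}

\textit{Proof of Theorem \ref{classical}.} As before, we may assume that $|C^\times|$ is countable. Let $z$ be the coordinate on $\Omega$. Make the following substitutions.
\begin{itemize}
\item Replace $F$ by $C$, and $[a]$ by $a$.
\item Replace the primitive elements by the functions $z-a$, the function $z$ taking the place of $p$.
\item Replace the $Y_I$ by the closed concentric discs, or annuli, which exhaust $\Omega$. When $\Omega$ is a disc or the line, the restrictions on radii involving $\delta(\xi,p)$ are replaced by the requirement that the disc or annulus be contained in $Y_I$.
\end{itemize}
The statements of Section \ref{tree} become the usual properties of the Berkovich line. Proposition \ref{krull} follows directly from Krull's theorem, without the approximation lemma. In Lemma \ref{linked}, the field $\Lambda_0$ contains $C$, so it has characteristic $0$.

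The remaining arguments use only these statements, Tate acyclicity, the gluing of vector bundles, the density of restriction maps, and the fact that the rings $\O(Y_I)$ are principal. They apply without change. \qed
\\

\textit{Proof of Theorem \ref{curve}.} By the assumption on the coefficients, $\varphi$ sends solutions over the interval $[\rho_1,\rho_2]$ to solutions over $[\rho_1^p,\rho_2^p]$. Proposition \ref{local}, applied at a cut point of the skeleton, gives a non-zero solution $x_+$ over an interval $J'_+\subset\,]b,a^{1/p}[$. Then $\varphi(x_+)$ is a solution over an interval $J'_-\subset\,]b^p,a[$. Choose $\rho\in|F^\times|$ in the interior of $J'_+$.

Apply Proposition \ref{existence} to the three solutions $\varphi(x_+)$, $x$ and $x_+$. For the smaller intervals, take a neighbourhood of $\rho^p$, the interval $J$, and a neighbourhood of $\rho$.

The curve $X$ is obtained from $Y_{[\rho^p,\rho]}$ by identifying the two boundary circles through $\varphi$. Under this identification, the parts of the two extreme cells which lie in $Y_{[\rho^p,\rho]}$ merge into a single annulus, carrying the solution $x_+$. We obtain a patchwork on $X$, each cell of which has an affinoid neighbourhood that lifts to $Y$.

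The three steps in the proof of Proposition \ref{patching} take place on these neighbourhoods. For each large $M$, they produce a solution with values in a line bundle on $X$, given on $Y_J$ by $\Sigma_{Q_0}(w_{Q_0})$. This tends to $x$ when $M\to\infty$. \qed

\end{document}
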